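\documentclass{amsart}
\usepackage{times}
\usepackage{amssymb}

\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newcommand{\sub}{\subseteq}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ex}{\mathbf{E}}
\newcommand{\pr}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title[Boundary Harnack inequality for $\infty$-harmonic functions]{Boundary Harnack inequality for $\infty$-harmonic functions in uniform domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the scale invariant boundary Harnack inequality for the infinity Laplacian in all uniform domains of $\R^n$, and hence in Lipschitz domains, with a constant independent of $n$. We also show that for $n \ge 3$ the quotient of two solutions need not have a boundary limit, even in a Lipschitz cone.
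\end{abstract}

\maketitle

\section{Introduction and main theorems}
\label{sec:intro}

The infinity Laplace equation
\begin{align*}
  \Delta_\infty u = \sum_{i, j = 1}^n \partial_i u \, \partial_j u \, \partial_{ij} u = 0
\end{align*}
was derived by Aronsson~\cite{bib:a67} in his work on optimal Lipschitz extensions. Its viscosity solutions are called \emph{$\infty$-harmonic functions}. Jensen~\cite{bib:j93} proved that they are determined by their boundary values, and Crandall, Evans and Gariepy~\cite{bib:ceg01} characterized them by comparison with cones. Peres, Schramm, Sheffield and Wilson~\cite{bib:pssw09} represented them, on any length space, as the values of a random tug-of-war game.

The boundary Harnack inequality states that two positive solutions which vanish on a piece of the boundary do so at the same rate. For the Laplacian it holds in Lipschitz~\cite{bib:a78, bib:d77, bib:w78}, non-tangentially accessible~\cite{bib:jk82} and uniform domains~\cite{bib:a01}. For the $p$-Laplacian with $1 < p < \infty$, Lewis and Nystr{\"o}m proved it in Lipschitz domains, together with H{\"o}lder continuity of the quotient~\cite{bib:ln07, bib:ln10}, and Hara~\cite{bib:h26} has recently treated uniform domains. Much less is known for $p = \infty$. Bhattacharya~\cite{bib:b07} obtained the inequality for $C^2$ boundaries. Lewis and Nystr{\"o}m~\cite{bib:ln08} proved it in planar domains bounded by a quasicircle, by two-dimensional methods (see also~\cite{bib:lun11}). To our knowledge, for $n \ge 3$ the problem has remained open even for Lipschitz domains. We solve it for all uniform domains, whose definition is recalled in the Preliminaries section.

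\begin{theorem}
\label{th:bhi}
For every $A \ge 1$ there is a constant $c = c(A)$ such that the following holds. Let $\Omega$ be an $A$-uniform domain in $\R^n$, $\xi \in \partial \Omega$ and $0 < R < \frac{1}{2} \diam \Omega$. If $u$ and $v$ are positive and $\infty$-harmonic in $\Omega \cap B(\xi, 10 A R)$, and vanish continuously on $\partial \Omega \cap B(\xi, 10 A R)$, then
\begin{align}
\label{eq:bhi}
  \frac{u(x)}{v(x)} & \le c \, \frac{u(y)}{v(y)} \, , & x, y \in \Omega \cap B(\xi, R) \, .
\end{align}
The same is true, with the same constant, when $\R^n$ is replaced by any geodesic metric space in which closed balls are compact.
\end{theorem}

The last statement covers finite-dimensional normed spaces, Carnot groups, and the Sierpi{\'n}ski triangle and carpet with their shortest-path metrics. Our second result shows that the other half of the theorem of Lewis and Nystr{\"o}m, the continuity of the quotient, is false for $p = \infty$.

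\begin{theorem}
\label{th:example}
Let $n \ge 3$. There are an open cone $\Gamma \sub \R^n$, which is the region above the graph of a Lipschitz function, and positive $\infty$-harmonic functions $u$, $v$ in $\Gamma$, vanishing continuously on $\partial \Gamma$, such that $u / v$ has no limit at the origin. In particular, $u$ and $v$ are not proportional.
\end{theorem}

One step of our proof, the bound~\eqref{eq:escape}, is an elementary version of an idea from the theory of jump processes, used by Kaleta and Kwa{\'s}nicki~\cite[Lemma~3]{bib:kk10} on the Sierpi{\'n}ski triangle and earlier in~\cite{bib:bkk08} on $\R^n$. Dynkin's formula for a cutoff function bounds the probability of a distant exit from a set by the mean exit time, with a constant that does not depend on the set. Our main tool is an estimate for \emph{differences} of $\infty$-harmonic functions (Lemma~\ref{lem:local}). If $0 \le u, v \le 1$ in an arbitrary open set $D$ and $u \le v$ on $\partial D \cap B(x, R)$, then
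\begin{align}
\label{eq:intro}
  u(x) - v(x) \le 216 \left( \frac{\dist(x, \partial D)}{R} \right)^{1/3} .
\end{align}
It is essential here that no modulus of continuity of the boundary values appears. Theorem~\ref{th:bhi} follows from~\eqref{eq:intro} by a version of the box method of Bass and Burdzy~\cite{bib:bb91}; see also~\cite{bib:a01}.

There are two obstacles on the way to~\eqref{eq:intro}. The first is that $u - v$ comes with no process to which a cutoff function could be applied. We build from $u$ and $v$ a chain with jumps of size at most $r$, using the maxima and minima over balls of Armstrong and Smart~\cite{bib:as10}. Its exit time is controlled by a variant of the backtracking strategy of~\cite{bib:pssw09}, whose analytic counterpart is the patching procedure of~\cite{bib:cgw07}. These two papers also contain qualitative comparison principles in unbounded sets. The second obstacle is that $r$ must be small where $u$ or $v$ is steep, while the exit time grows as $r$ decreases. We therefore run the chain only until the slope doubles, and then restart it with shorter jumps. The resulting errors form a geometric series.

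Section~\ref{sec:pre} collects definitions and elementary facts. Estimate~\eqref{eq:intro} and Theorem~\ref{th:bhi} are proved in Section~\ref{sec:estimates}, and Theorem~\ref{th:example} in Section~\ref{sec:example}.

\section{Preliminaries}
\label{sec:pre}

The material of this section is mostly standard, and we include the short arguments.

\medskip

\noindent\textit{1. Domains.}
Let $(X, \varrho)$ be a metric space in which closed balls are compact and any two points $x, y$ are joined by a curve of length $\varrho(x, y)$. Open and closed balls are denoted by $B(x, r)$ and $\ol{B}(x, r)$. Curves are rectifiable and parametrized by arc length. The letter $D$ stands for an open set different from $X$, and $\delta_D(x) = \dist(x, X \setminus D)$. For $x \in D$ this is also the distance to $\partial D$. The \emph{quasihyperbolic distance} is
\begin{align*}
  k_D(x, y) = \inf_\gamma \int_\gamma \frac{ds}{\delta_D} \, ,
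\end{align*}
where $\gamma$ runs over the curves joining $x$ and $y$ in $D$.

An open set $\Omega \ne X$ is an \emph{$A$-uniform domain} if any $x, y \in \Omega$ are joined by a curve $\gamma : [0, \ell] \to \Omega$ such that
\begin{align}
\label{eq:uniform}
  \ell & \le A \varrho(x, y) \, , & A \, \delta_\Omega(\gamma(t)) & \ge \min(t, \ell - t) \, .
\end{align}
Bounded Lipschitz domains and regions above Lipschitz graphs are uniform.

\medskip

\noindent\textit{2. Comparison with cones.}
We write $V \Subset D$ when $\ol{V}$ is a compact subset of $D$.

\begin{definition}
\label{def:harmonic}
A continuous function $u$ on $D$ is \emph{$\infty$-subharmonic} if for every nonempty open $V \Subset D$, $z \in X \setminus V$ and $b \ge 0$, the maximum of $u - b \varrho(\cdot, z)$ over $\ol{V}$ is attained on $\partial V$. A function $v$ is \emph{$\infty$-superharmonic} if $-v$ is $\infty$-subharmonic. A function with both properties is \emph{$\infty$-harmonic}.
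\end{definition}

In $\R^n$, viscosity solutions of $\Delta_\infty u = 0$ are $\infty$-harmonic in this sense~\cite{bib:ceg01}. So are absolutely minimizing Lipschitz extensions on length spaces~\cite{bib:pssw09}. The property in Definition~\ref{def:harmonic} extends to all bounded open $V \sub D$ such that $u$ is continuous on $\ol{V}$, as one sees by applying it to a superlevel set of $u - b \varrho(\cdot, z)$.

Let $u$ be $\infty$-subharmonic and $v$ be $\infty$-superharmonic in $D$. For $0 < r < \delta_D(x)$ put
\begin{align*}
  u^r(x) & = \max_{\ol{B}(x, r)} u \, , & v_r(x) & = \min_{\ol{B}(x, r)} v \, .
\end{align*}
Taking $V = B(x, r) \setminus \{x\}$, $z = x$ and $b = (u^r(x) - u(x)) / r$, we get $u \le u(x) + b \varrho(\cdot, x)$ in $\ol{B}(x, r)$. The same applies to $-v$. Hence
\begin{align}
\label{eq:monotone}
  \frac{u^r(x) - u(x)}{r} \quad \text{and} \quad \frac{v(x) - v_r(x)}{r} \quad \text{are nondecreasing in $r$.}
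\end{align}
Their limits as $r \searrow 0$ are the \emph{slopes} $S^+ u(x)$ and $S^- v(x)$. Both quotients are upper semicontinuous in $x$, and therefore so are the slopes.

Along any curve in $D$, traversed in either direction, the upper right Dini derivatives of $u$ and $-v$ are at most $S^+ u$ and $S^- v$. Thus $u$ is $L$-Lipschitz along every curve on which $S^+ u \le L$, and similarly for $v$.

If $v \ge 0$, then~\eqref{eq:monotone} gives $v_r(x) \ge (1 - r / \delta_D(x)) \, v(x)$. Consequently, on each component of $D$ the function $v$ is either positive or identically zero, and $S^- v \le v / \delta_D$. For positive $v$, integration along curves yields the Harnack inequality (cf.~\cite{bib:lm95})
\begin{align}
\label{eq:harnack}
  |\log v(x) - \log v(y)| & \le k_D(x, y) \, , & x, y \in D \, .
\end{align}

The following observation is taken from~\cite{bib:as10}.

\begin{proposition}
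\label{prop:step}
If $\delta_D(y) > 2 r$, then there are points $y^+, y^- \in \ol{B}(y, r)$ such that
\begin{align}
\label{eq:up}
  u^r(y^+) - u^r(y) & \ge u^r(y) - u(y) \, , \\
\label{eq:down}
  v_r(y^-) + v_r(y') & \le 2 v_r(y) \qquad \text{for all } y' \in \ol{B}(y, r) \, .
\end{align}
\end{proposition}

\begin{proof}
The ball $\ol{B}(y, 2r)$ is the union of the balls $\ol{B}(y', r)$ with $y' \in \ol{B}(y, r)$. Hence we can choose $y^\pm$ so that $u^r(y^+) = u^{2r}(y)$ and $v_r(y^-) = v_{2r}(y)$. Since $v_r(y') \le v(y)$, both inequalities follow from~\eqref{eq:monotone}.
\end{proof}

\smallskip

\noindent\textit{3. Jump chains and the cutoff function.}
Let $(\Xi_k)$ be a Markov chain with a fixed initial state and two possible moves from each state. Its generator is $\cA \Phi(s) = \ex(\Phi(\Xi_{k+1}) \mid \Xi_k = s) - \Phi(s)$. Dynkin's formula
\begin{align}
\label{eq:dynkin}
  \ex \Phi(\Xi_\tau) - \Phi(\Xi_0) = \ex \sum_{k < \tau} \cA \Phi(\Xi_k)
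\end{align}
holds for bounded stopping times $\tau$, and also when $\ex \tau < \infty$ and $\Phi$ is bounded.

Our chain will be of the form $\Xi_k = (Y_k, M_k)$, where $Y_k \in X$, $Y_0 = x$ and $\varrho(Y_k, Y_{k+1}) \le r$. For such a chain a Lipschitz cutoff function is smooth enough. Indeed, if $\varphi(y) = \max(1 - 2 \varrho(x, y) / \rho, 0)$, then $|\cA \varphi| \le 2 r / \rho$, and so the argument of~\cite[Lemma~3]{bib:kk10} gives
\begin{align}
\label{eq:escape}
  \pr \bigl( Y_\tau \notin B(x, \tfrac{\rho}{2}) \bigr) \le \ex \bigl( \varphi(x) - \varphi(Y_\tau) \bigr) \le \frac{2 r}{\rho} \, \ex \tau \, .
\end{align}

\smallskip

\noindent\textit{4. Homogeneous barriers.}
This paragraph is needed only for Theorem~\ref{th:example}. Here $X = \R^3$, and sub- and supersolutions of $\Delta_\infty u = 0$ are continuous and understood in the viscosity sense. By~\cite{bib:j93} (see also~\cite{bib:as10}), on a bounded domain the Dirichlet problem with Lipschitz data has a solution, and a subsolution lies below a supersolution if it does so on the boundary.

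Let $\angle(x, q)$ be the angle between two nonzero vectors, and $\angle(x, Q) = \min_{q \in Q} \angle(x, q)$ for a compact subset $Q$ of the unit sphere $S^2$. The function
\begin{align*}
  F(t) & = \cos^{4/3}(\tfrac{\pi}{4} - t) - \sin^{4/3}(\tfrac{\pi}{4} - t) \, , & 0 \le t \le \tfrac{\pi}{4} \, ,
\end{align*}
increases strictly from $0$ to $1$. Define
\begin{align*}
  U_q(x) & = |x|^{4/3} F(\tfrac{\pi}{4} - \angle(x, q)) \, , & W_Q(x) & = |x|^{4/3} F(\angle(x, Q)) \, ,
\end{align*}
whenever the angle involved is at most $\frac{\pi}{4}$. We extend $U_q$ by zero to all of $\R^3$.

\begin{proposition}
\label{prop:barrier}
The function $U_q$ is a subsolution in $\R^3$. The function $W_Q$ is a supersolution in every open subset of $\R^3 \setminus \{0\}$ on which $0 < \angle(\cdot, Q) \le \frac{\pi}{4}$.
\end{proposition}

\begin{proof}
Aronsson's function $s^{4/3} - t^{4/3}$~\cite{bib:a84} is a classical solution in the planar sector $0 < t < s$. Away from the axis, $\Delta_\infty$ acts on an axially symmetric function as the planar operator in a meridian half-plane. Hence $U_q$ and $W_{\{q\}}$ are classical solutions where $0 < \angle(\cdot, q) < \frac{\pi}{4}$.

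Let $\psi \in C^2$ touch $U_q$ from above at a point $x$ outside this region. If $U_q(x) = 0$, then $\psi$ has a local minimum at $x$, and $\nabla \psi(x) = 0$. Otherwise $x = s q$ with $s > 0$ and $|q| = 1$. Then $\nabla \psi(x) = \frac{4}{3} s^{1/3} q$ and $\partial_{qq} \psi(x) \ge \frac{4}{9} s^{-2/3}$. In both cases $\Delta_\infty \psi(x) \ge 0$.

Now let $\psi$ touch $W_Q$ from below at $x$, and let $q \in Q$ realize $\angle(x, Q)$. If this angle is less than $\frac{\pi}{4}$, then $\psi$ also touches $W_{\{q\}}$ from below, and so $\Delta_\infty \psi(x) \le 0$. The case $\angle(x, Q) = \frac{\pi}{4}$ cannot occur. Indeed, the restriction of $\psi$ to the sphere of radius $|x|$ would then have a local maximum at $x$. After a rotation of $x$ towards $q$ by a small angle $t$, the value of $\psi$ would drop by $O(t^2)$, while that of $W_Q$ drops by at least $|x|^{4/3} \sin^{4/3} t$.
\end{proof}

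\section{Estimates of $\infty$-harmonic functions}
\label{sec:estimates}

In the first three lemmas $D$ is an arbitrary open set different from $X$, the functions $u, v : \ol{D} \to [0, 1]$ are continuous, $u$ is $\infty$-subharmonic in $D$ and $v$ is $\infty$-superharmonic in $D$. We write $w = u - v$ and $w_+ = \max(w, 0)$. We begin with the construction of the chain.

\begin{lemma}
\label{lem:chain}
Let $r > 0$ and $0 < \eps \le \frac{1}{2}$. Let $O \sub D$ be a set on which $\delta_D > 2 r$ and $u^r - u \le 2 \eps$, and let $x \in O$ satisfy $u^r(x) - u(x) \ge \eps$. Then there are a chain $(Y_k, M_k)$ with $Y_0 = x$ and $\varrho(Y_k, Y_{k+1}) \le r$, and a stopping time $\tau$, such that $Y_k \in O$ for $k < \tau$ and
\begin{align}
\label{eq:chain}
  \ex \tau & \le \eps^{-2} \, , &
  w(x) & \le \ex \bigl( (u^r - v_r)_+(Y_\tau) \; ; \; Y_\tau \notin O \bigr) \, .
\end{align}
\end{lemma}

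\begin{proof}
Write $f = u^r$ and $g = v_r$. These functions are defined on $O' = \bigcup_{y \in O} \ol{B}(y, r)$ and take values in $[0, 1]$. For each $y \in O$ fix $y^+$ and $y^-$ as in Proposition~\ref{prop:step}.

Call a pair $(y, m) \in O' \times \R$ \emph{admissible} if there is a finite sequence $y = y_0, y_1, \ldots, y_l$, with $l \ge 0$, such that $y_0, \ldots, y_{l-1} \in O$, $y_l \notin O$, consecutive points are at distance at most $r$, and
\begin{align*}
  f(y_i) & \ge m + i \eps \, , & 0 \le i \le l \, .
\end{align*}
We call such a sequence a \emph{ladder} for $(y, m)$. An admissible pair satisfies $m \le f(y)$, and it remains admissible when $m$ is decreased. We claim that
\begin{align}
\label{eq:ladder}
  \text{if $y \in O$ and $f(y) - u(y) \ge a \ge \eps$, then $(y^+, f(y) + a)$ is admissible.}
\end{align}
Let $y_{-1} = y$, and let $y_{i+1} = y_i^+$ as long as $y_i \in O$. By~\eqref{eq:up}, $f(y_0) - f(y_{-1}) \ge a$. For $i \ge 0$ we have $u(y_i) \le f(y_{i-1})$, and so, again by~\eqref{eq:up},
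\begin{align*}
  f(y_{i+1}) - f(y_i) \ge f(y_i) - u(y_i) \ge f(y_i) - f(y_{i-1}) \, .
\end{align*}
Thus all increments are at least $a$. Since $f \le 1$, the sequence leaves $O$ after finitely many steps, and~\eqref{eq:ladder} follows.

By~\eqref{eq:ladder}, the pair $(x^+, f(x) + \eps)$ has a ladder. Putting $x$ in front of it, we see that $(x, f(x))$ is admissible. This is the initial state of the chain. Let $(y, m)$ be an admissible pair with $y \in O$ and $m > 0$, fix a ladder $(y_i)$ for it, and put
\begin{align*}
  a = \max(\eps, m - u(y)) \, .
\end{align*}
Since $m \le f(y)$, we have $\eps \le a \le 2 \eps$. From $(y, m)$ the chain moves with equal probabilities to
\begin{align*}
  (y^-, m - a) \qquad \text{or} \qquad (y', m + a) \, ,
\end{align*}
where $y' = y_1$ if $a = \eps$, and $y' = y^+$ if $a > \eps$.

Both new pairs are admissible. For the first one, note that $f(y^-) \ge u(y) \ge m - a$. If $y^- \notin O$, then $y^-$ alone is a ladder. Otherwise $y^-, y_0, \ldots, y_l$ is a ladder, because $a \ge \eps$. For the second pair, if $a = \eps$, then $y_1, \ldots, y_l$ is a ladder. If $a > \eps$, then $a = m - u(y) \le f(y) - u(y)$, and we use~\eqref{eq:ladder} together with $m \le f(y)$.

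We stop the chain at $\tau = \min \{k : Y_k \notin O \text{ or } M_k \le 0\}$. Up to that time $-2 \eps \le M_k \le 1$, so that $|M_k| \le 1$. At every state visited before $\tau$,
\begin{align*}
  \cA m & = 0 \, , & \cA (m^2) & = a^2 \ge \eps^2 \, , & \cA g & \le 0 \, ,
\end{align*}
the last inequality being~\eqref{eq:down}. Formula~\eqref{eq:dynkin} for $m^2$ gives $\eps^2 \, \ex \min(\tau, k) \le 1$ for all $k$, which is the first part of~\eqref{eq:chain}. The same formula for $m - g(y)$ gives
\begin{align*}
  w(x) \le f(x) - g(x) \le \ex \bigl( M_\tau - g(Y_\tau) \bigr) \, .
\end{align*}
If $Y_\tau \in O$, then $M_\tau \le 0 \le g(Y_\tau)$. In every case $M_\tau \le f(Y_\tau)$. This proves the second part.
\end{proof}

For $L > 0$ consider the closed set
\begin{align*}
  Z_L = \partial D \cup \{y \in D : \max(S^+ u(y), S^- v(y)) \ge L\} \, .
\end{align*}
Let $y \in \ol{D}$ and let $z$ be a point of $Z_L$ nearest to $y$. A shortest curve from $y$ to $z$ stays in $D \setminus Z_L$ until it reaches $z$. Therefore
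\begin{align}
\label{eq:nearest}
  w(y) \le w(z) + 2 L \dist(y, Z_L) \, .
\end{align}
For the same reason,
\begin{align}
\label{eq:flat}
  u^r(y) \le u(y) + L r \quad \text{and} \quad v_r(y) \ge v(y) - L r \qquad \text{if } \dist(y, Z_L) > r \, .
\end{align}
Below, the supremum of $w_+$ over the empty set is taken to be zero.

\begin{lemma}
\label{lem:doubling}
If $L, \rho > 0$ and $x \in Z_L$, then
\begin{align}
\label{eq:doubling}
  w(x) \le \sup_{Z_{2L} \cap \ol{B}(x, \rho)} w_+ + \frac{12}{\sqrt{L \rho}} \, .
\end{align}
\end{lemma}

\begin{proof}
Denote the supremum by $\mu$. Since $w \le 1$, we may assume that $L \rho \ge 144$. Let
\begin{align*}
  \eps & = \frac{1}{4 \sqrt{L \rho}} \, , & r & = \frac{\eps}{L} \, , &
  O & = \{y \in D \cap B(x, \tfrac{\rho}{2}) : \dist(y, Z_{2L}) > 3 r\} \, .
\end{align*}
Then $\eps \le \frac{1}{2}$ and $3 r \le \frac{\rho}{2}$. By~\eqref{eq:nearest} with $2L$ in place of $L$,
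\begin{align}
\label{eq:stop}
  w(y) & \le \mu + 12 \eps \, , & y \in \bigl( \ol{D} \cap B(x, \tfrac{\rho}{2}) \bigr) \setminus O \, .
\end{align}
This settles the case $x \notin O$.

Suppose that $x \in O$. Replacing $(u, v)$ by $(1 - v, 1 - u)$ changes neither $w$ nor the sets $Z_L$, so we may assume that $S^+ u(x) \ge L$. By~\eqref{eq:monotone}, $u^r(x) - u(x) \ge \eps$, and by~\eqref{eq:flat}, $u^r - u \le 2 \eps$ on $O$. Thus Lemma~\ref{lem:chain} applies. From~\eqref{eq:escape} and~\eqref{eq:chain} we obtain
\begin{align*}
  \pr \bigl( Y_\tau \notin B(x, \tfrac{\rho}{2}) \bigr) \le \frac{2 r}{\rho \, \eps^2} = \frac{8}{\sqrt{L \rho}} \, .
\end{align*}
On this event we use the bound $u^r - v_r \le 1$. If instead $Y_\tau \in B(x, \frac{\rho}{2}) \setminus O$, then $\dist(Y_\tau, Z_{2L}) > 2 r$, because $Y_{\tau - 1} \in O$. By~\eqref{eq:flat} and~\eqref{eq:stop},
\begin{align*}
  (u^r - v_r)(Y_\tau) \le w(Y_\tau) + 4 \eps \le \mu + 16 \eps = \mu + \frac{4}{\sqrt{L \rho}} \, .
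\end{align*}
Now~\eqref{eq:doubling} follows from the second part of~\eqref{eq:chain}.
\end{proof}

\begin{lemma}
\label{lem:local}
If $x \in D$, $R > 0$ and $u \le v$ on $\partial D \cap B(x, R)$, then
\begin{align}
\label{eq:local}
  u(x) - v(x) \le 216 \left( \frac{\delta_D(x)}{R} \right)^{1/3} .
\end{align}
\end{lemma}

\begin{proof}
We may assume that $\delta = \delta_D(x) < \frac{R}{2}$. Let $L = \delta^{-2/3} R^{-1/3}$ and $\rho_j = 2^{-j/2} R / 8$. Put $R_0 = \frac{R}{2}$ and $R_{j+1} = R_j + \rho_j$. The radii $R_j$ increase to a limit $R_\infty < R$. Let $\mu_j$ be the supremum of $w_+$ over $Z_{2^j L} \cap \ol{B}(x, R_j)$.

Since $\dist(x, Z_L) \le \delta$, formula~\eqref{eq:nearest} gives $w(x) \le \mu_0 + 2 L \delta$. By Lemma~\ref{lem:doubling},
\begin{align*}
  \mu_j \le \mu_{j+1} + \frac{12}{\sqrt{2^j L \rho_j}} = \mu_{j+1} + \frac{12 \sqrt{8}}{2^{j/4} \sqrt{L R}} \, .
\end{align*}
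By~\eqref{eq:monotone}, both slopes are at most $1 / \delta_D$. Hence every point of $Z_{2^j L}$ is within distance $2^{-j} / L$ of $\partial D$. The function $w_+$ is continuous on the compact set $\ol{D} \cap \ol{B}(x, R_\infty)$ and vanishes on its intersection with $\partial D$, so $\mu_j \to 0$. As $12 \sqrt{8} / (1 - 2^{-1/4}) < 214$, we conclude that
\begin{align*}
  w(x) \le 2 L \delta + \frac{214}{\sqrt{L R}} = 216 \left( \frac{\delta}{R} \right)^{1/3} .
  \qedhere
\end{align*}
\end{proof}

We now pass from differences to quotients. Lemma~\ref{lem:local} is applied in sets of the form $\{u > t v\}$, about whose shape we know nothing. This is why its constant has to be independent of the set and of the boundary values.

\begin{lemma}
\label{lem:box}
For every $\beta > 0$ there is a constant $c_1 = c_1(\beta)$ such that the following holds. Let $\xi \in \partial D$ and $R > 0$, and let $u, v$ be nonnegative and continuous on $\ol{D} \cap \ol{B}(\xi, 2R)$, with $u = 0$ on $\partial D \cap B(\xi, 2R)$. Suppose that in $D \cap B(\xi, 2R)$ the function $u$ is $\infty$-subharmonic, $v$ is $\infty$-superharmonic, $u \le 1$ and $v \ge (\delta_D / R)^\beta$. Then $u \le c_1 v$ in $D \cap B(\xi, R)$.
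\end{lemma}

\begin{proof}
For $j \ge 0$ let $B_j = B(\xi, R + \frac{R}{j + 1})$ and
\begin{align*}
  \eta_j = 432 \, \bigl( (j + 1) (j + 2) \, (2^j t_0)^{-1/\beta} \bigr)^{1/3} \, ,
\end{align*}
where $t_0 = t_0(\beta)$ is so large that $\sum_j \eta_j \le \frac{1}{2}$. Define $t_{j+1} = t_j / (1 - \eta_j)$, so that $t_0 \le t_j \le 2 t_0$. We show by induction that
\begin{align}
\label{eq:box}
  u(x) \le t_j v(x) \qquad \text{if $x \in D \cap B_j$ and $u(x) > 2^{-j}$.}
\end{align}
For $j = 0$ there are no such points.

Assume~\eqref{eq:box}, and let $G = \{x \in D \cap B_j : u(x) > t_j v(x)\}$. The functions $2^j u$ and $2^j t_j v$ map $\ol{G}$ into $[0, 1]$, and $u \le t_j v$ on $\partial G \cap B_j$. Let $x \in G \cap B_{j+1}$. The ball with center $x$ and radius $R / ((j + 1)(j + 2))$ is contained in $B_j$, and
\begin{align*}
  \delta_G(x) \le \delta_D(x) \le R \, v(x)^{1/\beta} \le R \, (2^j t_0)^{-1/\beta} \, .
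\end{align*}
Lemma~\ref{lem:local} in the set $G$ yields $u(x) - t_j v(x) \le 2^{-j-1} \eta_j$. If $u(x) > 2^{-j-1}$, this implies $(1 - \eta_j) u(x) \le t_j v(x)$, that is, $u(x) \le t_{j+1} v(x)$. At the points of $(D \cap B_{j+1}) \setminus G$ the last inequality is obvious. This proves~\eqref{eq:box} for all $j$, and the lemma follows with $c_1 = 2 t_0$.
\end{proof}

The geometry of the domain is used only to verify the two bounds assumed in Lemma~\ref{lem:box}. The upper one is a Carleson estimate, which we prove along the usual lines; see~\cite{bib:cfms81}.

\begin{lemma}
\label{lem:quasi}
Let $\xi \in \partial D$, $x_0 \in D$, $R > 0$ and $\beta \ge 3$, and suppose that
\begin{align}
\label{eq:quasi}
  k_D(x, x_0) & \le \beta \log \frac{\beta R}{\delta_D(x)} \, , & x \in D \cap B(\xi, 3R) \, .
\end{align}
If $u$ and $v$ are positive and $\infty$-harmonic in $D$, and vanish continuously on $\partial D \cap B(\xi, 4R)$, then, with $c_2 = c_2(\beta)$,
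\begin{align*}
  \frac{u(x)}{v(x)} & \le c_2 \, \frac{u(x_0)}{v(x_0)} \, , & x \in D \cap B(\xi, R) \, .
\end{align*}
\end{lemma}

\begin{proof}
We may assume that $u(x_0) = v(x_0) = 1$. By~\eqref{eq:harnack} and~\eqref{eq:quasi},
\begin{align}
\label{eq:power}
  u \le \left( \frac{\beta R}{\delta_D} \right)^{\beta} \quad \text{and} \quad v \ge \left( \frac{\delta_D}{\beta R} \right)^{\beta} \qquad \text{in } D \cap B(\xi, 3R) \, .
\end{align}
The function $(3R - \varrho(\cdot, \xi))^\beta u$ attains its maximum over $\ol{D} \cap \ol{B}(\xi, 3R)$ at a point $y \in D$ with $t = 3R - \varrho(y, \xi) > 0$. In particular, $u \le 2^\beta u(y)$ on $\ol{D} \cap \ol{B}(y, \frac{t}{2})$.

Suppose that $\delta_D(y) < 2^{-\beta-2} t$, and let $z \in \partial D$ be a point nearest to $y$. The set $V = D \cap B(z, \frac{t}{4})$ contains $y$ and is contained in $B(y, \frac{t}{2})$. On $\partial V$ we have
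\begin{align*}
  u \le 2^{\beta+2} \, t^{-1} u(y) \, \varrho(\cdot, z) \, .
\end{align*}
By comparison with cones this holds also at $y$, which gives $u(y) < u(y)$, a contradiction.

Hence $\delta_D(y) \ge 2^{-\beta-2} t$, and~\eqref{eq:power} gives $t^\beta u(y) \le c_3 R^\beta$ with $c_3 = (2^{\beta+2} \beta)^\beta$. By the choice of $y$, we get $u \le c_3$ in $D \cap B(\xi, 2R)$. It remains to apply Lemma~\ref{lem:box} to $u / c_3$ and $\beta^\beta v$.
\end{proof}

Condition~\eqref{eq:quasi} holds in every bounded John domain, with $x_0$ its center and with $\beta$ depending on the domain and on $R$. So Lemma~\ref{lem:quasi} gives a boundary Harnack inequality in such domains as well, though not a scale invariant one.

\begin{proof}[Proof of Theorem~\ref{th:bhi}]
Let $D = \Omega \cap B(\xi, 10 A R)$. Join a point of $\Omega \cap B(\xi, \frac{R}{4})$ to a point of $\Omega \setminus B(\xi, R)$ by a curve satisfying~\eqref{eq:uniform}, and let $x_0$ be a point of this curve with $\varrho(x_0, \xi) = \frac{R}{2}$. Then $\delta_\Omega(x_0) \ge R / (4A)$.

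Let $x \in D \cap B(\xi, 3R)$, and let $\gamma : [0, \ell] \to \Omega$ be a curve from $x$ to $x_0$ satisfying~\eqref{eq:uniform}. Then $\ell \le 4 A R$ and $\gamma$ lies in $B(\xi, 5 A R)$, where $\delta_D = \delta_\Omega$. For $t \le \frac{\ell}{2}$,
\begin{align*}
  \delta_D(\gamma(t)) \ge \max \Bigl( \frac{t}{A}, \, \delta_D(x) - t \Bigr) \ge \frac{t + \delta_D(x)}{3 A} \, ,
\end{align*}
and a symmetric bound holds on the other half of $\gamma$. By integration,
\begin{align*}
  k_D(x, x_0) \le 3 A \log \frac{5 A R}{\delta_D(x)} + 3 A \log \frac{5 A R}{\delta_D(x_0)} \le 3 A \log \frac{100 A^3 R}{\delta_D(x)} \, .
\end{align*}
Thus~\eqref{eq:quasi} holds with $\beta = 100 A^3$. Lemma~\ref{lem:quasi}, applied to $(u, v)$ and to $(v, u)$, gives~\eqref{eq:bhi} with $c = c_2^2$.
\end{proof}

\section{Quotients without a boundary limit}
\label{sec:example}

We use a cone with two equal lobes, in analogy with the dumbbell on which Hynd, Smart and Yu~\cite{bib:hsy13} found more than one $\infty$-ground state. Let $e_1, e_2 \in S^2$ satisfy $\angle(e_1, e_2) = \frac{\pi}{3}$, and put
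\begin{align*}
  K_i & = \{x \in \R^3 \setminus \{0\} : \angle(x, e_i) < \tfrac{\pi}{4}\} \, , & \Gamma & = K_1 \cup K_2 \, .
\end{align*}
Both open convex cones $K_i$ contain $e_1 + e_2$. Taking this direction as vertical, each of them is the region above a Lipschitz graph, and hence so is $\Gamma$.

\begin{lemma}
\label{lem:super}
There are $\lambda > 1$ and a function $W$, continuous on $\ol{\Gamma}$ and vanishing on $\partial \Gamma$, which is a supersolution in $\Gamma$ and satisfies $W \ge \lambda U_{e_2}$ and $W(t e_1) = t^{4/3}$ for $t > 0$.
\end{lemma}

\begin{proof}
If a spherical triangle has two sides of lengths $t$ and $\frac{\pi}{4}$ meeting at an angle $\vartheta$, then its third side $s$ satisfies
\begin{align}
\label{eq:cosine}
  \sqrt{2} \cos s = \cos t + \sin t \cos \vartheta \, .
\end{align}

Let $P = S^2 \setminus \Gamma$. At any $x \in S^2 \cap \Gamma$ other than $e_1$ and $e_2$ there is a tangent direction which makes an angle of at least $\frac{\pi}{2}$ with the directions to both $e_1$ and $e_2$. By~\eqref{eq:cosine}, the arc of length $\frac{\pi}{4}$ in this direction ends outside $\ol{\Gamma}$. Therefore $\angle(\cdot, P) \le \frac{\pi}{4}$, with equality exactly on the rays through $e_1$ and $e_2$. By Proposition~\ref{prop:barrier}, $W_P$ is a supersolution in $\Gamma$. It vanishes continuously on $\partial \Gamma$, and $W_P \ge U_{e_2}$ by the triangle inequality.

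Let $Q$ consist of the three points of $S^2$ at angular distance $\frac{\pi}{4}$ from $e_1$, in the directions making the angles $\pi$ and $\pm \frac{\pi}{3}$ with the direction to $e_2$. Since $\frac{1}{2} + \frac{\sqrt{3}}{4} < 1$, formula~\eqref{eq:cosine} shows that $\angle(e_2, Q) = \frac{\pi}{4} + \eta$ with $0 < \eta < \frac{\pi}{4}$. In particular, $Q \sub P$. Every direction at $e_1$ is within $\frac{\pi}{3}$ of the direction to some point of $Q$. Hence, by~\eqref{eq:cosine} again, $\angle(x, Q) < \frac{\pi}{4}$ for all $x \in S^2 \setminus \{e_1\}$ close to $e_1$. It follows that the sets
\begin{align*}
  E & = \{x \in S^2 \cap \ol{\Gamma} : \angle(x, Q) \ge \tfrac{\pi}{4}\} \setminus \{e_1\} \, , &
  E_0 & = \{x \in E : \angle(x, Q) = \tfrac{\pi}{4}\}
\end{align*}
are compact. As $E_0$ contains neither $e_1$ nor $e_2$, we have $W_P < 1$ on $E_0$. We may thus choose $\lambda > 1$ so that
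\begin{align}
\label{eq:lambda}
  \lambda W_P & < 1 \quad \text{on } E_0 \, , &
  \lambda F(t) & \le F(t + \eta) \quad \text{for } 0 \le t \le \tfrac{\pi}{4} - \eta \, .
\end{align}
Let $W(0) = 0$, and for other $x \in \ol{\Gamma}$ define
\begin{align*}
  W(x) =
  \begin{cases}
    \lambda W_P(x) & \text{if } x / |x| \in E \, , \\
    \min(\lambda W_P(x), W_Q(x)) & \text{otherwise.}
  \end{cases}
\end{align*}
By the first part of~\eqref{eq:lambda}, $W = \lambda W_P$ in a relative neighborhood of every $x$ with $x / |x| \in E$. In the rest of $\Gamma$, which is an open set, $W$ is the minimum of two supersolutions, by Proposition~\ref{prop:barrier}. So $W$ is a continuous supersolution. Clearly it vanishes on $\partial \Gamma$, and $W(t e_1) = t^{4/3}$.

Since $W_P \ge U_{e_2}$, it remains to check that $W_Q(x) \ge \lambda U_{e_2}(x)$ when $x \in K_2$ and $x / |x| \notin E$. With $t = \frac{\pi}{4} - \angle(x, e_2)$, the triangle inequality gives $t + \eta \le \angle(x, Q) \le \frac{\pi}{4}$, and the second part of~\eqref{eq:lambda} applies.
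\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:example}]
Let $n = 3$, and let $h_k$ be the solution of the Dirichlet problem in $\Gamma \cap B(0, k)$ with boundary values $\lambda U_{e_2}$. By Proposition~\ref{prop:barrier}, Lemma~\ref{lem:super} and the comparison principle, $\lambda U_{e_2} \le h_k \le W$. By~\eqref{eq:monotone}, the functions $h_k$ are locally uniformly Lipschitz in $\Gamma$. A subsequence converges locally uniformly to a viscosity solution $u$ with $\lambda U_{e_2} \le u \le W$. This function vanishes continuously on $\partial \Gamma$, and it is positive because $\Gamma$ is connected. Moreover,
\begin{align*}
  u(t e_1) & \le t^{4/3} \, , & u(t e_2) & \ge \lambda t^{4/3} \, , & t > 0 \, .
\end{align*}
Let $v$ be the composition of $u$ with the reflection which exchanges $e_1$ and $e_2$. Then $u / v \le 1 / \lambda$ on the ray through $e_1$, and $u / v \ge \lambda$ on the ray through $e_2$. So $u / v$ has no limit at the origin. For $n > 3$ we take the cone $\Gamma \times \R^{n-3}$ and the same functions, constant in the additional variables.
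\end{proof}

\end{document}
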